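\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}

\title[Boundary regularity of the eigenfunction]{Boundary Regularity of the First Eigenfunction\\ of the complex Monge-Amp\`ere operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the first Dirichlet eigenfunction of the complex Monge-Amp\`ere operator on a smooth bounded strongly convex domain of $\C^2$ is smooth up to the boundary. It was previously known to be of class $C^{1,1}$.

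We deduce this from a criterion valid on every strongly pseudoconvex domain of $\C^n$ and for every smooth positive density: the eigenfunction is smooth near a boundary point if and only if its Hessian satisfies an explicit lower bound in the complex tangential directions. The proof combines a two-point maximum principle with an iteration that constructs holomorphic coordinates in which the equation is close to a Grushin type model.

As an application, we show that smoothness up to the boundary is stable under perturbations of the domain and of the density.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\Subset\C^n$, $n\geq2$, be a smooth strongly pseudoconvex domain, let $0<f\in C^\infty(\bar\Omega)$, and set $\omega:=dd^c|\zeta|^2$. We study the boundary regularity of the plurisubharmonic solution of the eigenvalue problem
\begin{equation}\label{eq:EVP}
\left\lbrace
\begin{array}{lcl}
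(dd^cu)^n=(-\lambda u)^nf^n\omega^n & \textnormal{in} & \Omega,\\
u=0 & \textnormal{on} & \partial\Omega,\\
\Vert u\Vert_{C^0(\bar\Omega)}=1. & &
\end{array}
\right.
\end{equation}

P. Badiane and A. Zeriahi \cite{BZ23} proved that \eqref{eq:EVP} has a unique solution $(\lambda_1,u_1)$, and that $u_1$ is smooth in $\Omega$ with bounded Laplacian. They asked whether $u_1\in C^{1,1}(\bar\Omega)$. J. Chu, Y. Liu and N. McCleerey \cite{CLM24} showed that this holds, and raised the question of higher regularity. The theory of \cite{CKNS85} does not apply, because the right hand side vanishes on $\partial\Omega$. For degenerate equations regularity can stop at $C^{1,1}$: the pluricomplex Green function need not be $C^2$ up to the boundary \cite{BD88}.

For the real Monge-Amp\`ere eigenfunction, constructed by P.L. Lions \cite{Lio85}, global smoothness was proved in the plane by J. Hong, G. Huang and W. Wang \cite{HHW11}. N.Q. Le and O. Savin \cite{LS17} proved it in all dimensions, using the localization theorem of \cite{Sav14}. That theorem rests on the geometry of the sections of a convex function, and the authors of \cite{CLM24} point out that its method is not available in the complex case.

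Our first main result is the complex counterpart of the theorem of Hong, Huang and Wang on eigenfunctions. A smooth domain is called strongly convex if the principal curvatures of its boundary are positive.

\begin{theorem}\label{thm:convex}
Let $\Omega\Subset\C^2$ be a smooth strongly convex domain and $f\equiv1$. Then $u_1\in C^\infty(\bar\Omega)$.
\end{theorem}

The second one holds for all $n$, $\Omega$ and $f$. For $\zeta\in\Omega$ and $\xi\in\C^n$, set
$$
Q_\zeta(\xi):=\tfrac12D^2u_1(\zeta)(\xi,\xi)=\sum(u_1)_{j\bar k}\,\xi_j\bar\xi_k+\Re\sum(u_1)_{jk}\,\xi_j\xi_k .
$$
Let $q\in\partial\Omega$, and let $\rho$ be a smooth defining function with $d\rho(q)=du_1(q)$. The Levi form $\mathcal L_q(\xi):=\sum\rho_{j\bar k}(q)\xi_j\bar\xi_k$ on the complex tangent space $T^\C_q$ of $\partial\Omega$ does not depend on the choice of $\rho$. The Hermitian part of a real quadratic form $Q$ is $Q^h(\xi):=\frac12(Q(\xi)+Q(i\xi))$.

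\begin{theorem}\label{thm:criterion}
Let $\Omega\Subset\C^n$ be a smooth strongly pseudoconvex domain, $0<f\in C^\infty(\bar\Omega)$ and $q\in\partial\Omega$. The following are equivalent.

$(1)$ The function $u_1$ is $C^\infty$ in a neighborhood of $q$ in $\bar\Omega$.

$(2)$ The function $u_1$ is $C^2$ in a neighborhood of $q$ in $\bar\Omega$.

$(3)$ There is a real quadratic form $Q_*$ on $T_q^\C$ such that, for all $\xi\in T_q^\C\setminus\{0\}$,
\begin{equation}\label{eq:crit}
\liminf_{\Omega\ni\zeta\to q}Q_\zeta(\xi)\geq Q_*(\xi)
\qquad\text{and}\qquad
Q_*^h(\xi)>\Big(1-\frac2n\Big)\mathcal L_q(\xi).
\end{equation}
\end{theorem}

The constant $1-2/n$ vanishes when $n=2$. In that dimension it is therefore enough that the level sets of $u_1$ be uniformly convex in the complex tangential direction, and this is how we obtain Theorem \ref{thm:convex}. The method also gives a stability result.

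\begin{coro}\label{cor:open}
The set of pairs $(\Omega,f)$ for which $u_1\in C^\infty(\bar\Omega)$ is open in the $C^\infty$ topology. In particular it contains a neighborhood of $(\Omega,1)$ when $\Omega$ is a ball of $\C^n$ or a smooth strongly convex domain of $\C^2$.
\end{coro}

We do not know whether \eqref{eq:crit} always holds. Thus the question of \cite{CLM24} is not settled here for arbitrary strongly pseudoconvex domains, nor for arbitrary strongly convex domains when $n\geq3$.

\smallskip

Let us indicate the origin of our tools. Regularity criteria for degenerate real equations in the plane were obtained by P. Guan \cite{Gua97} and by J. Hong and W. Wang \cite{HW09}. Section 3 follows the perturbation scheme of \cite{CC95,LS17}. The linear slidings of \cite{LS17} are replaced by polynomial holomorphic shears, and since we have no partial Legendre transform we run the scheme to every order. Our use of second differences comes from \cite{BT76} and \cite{Kor83}. The idea that convexity prevents a complex Hessian from degenerating appears in the work of J. Hu \cite{Hu24}; see also \cite{CHS26}. The log-concavity of $-u_1$ in the setting of Theorem \ref{thm:convex} is due to C. Chen, J. Li and X.-N. Ma \cite{CLMa26}, and also to Zhang and Zhou (see the introduction of \cite{Wu26}). The main new steps are Propositions \ref{prop:lower} and \ref{prop:flat}, which take the place of the localization theorem.

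\smallskip

Section 2 collects the tools we need. In Section 3 we prove that solutions close to a model solution are regular. In Section 4 we establish the tangential estimates and prove Theorem \ref{thm:criterion} and Corollary \ref{cor:open}. Section 5 contains the proof of Theorem \ref{thm:convex}.

\section{Preliminaries}

We write $\zeta=(z,w)\in\C^{n-1}\times\C$, $w=x+it$ and $z\cdot p=\sum z_ap_a$. The norm of a polynomial is the sum of the moduli of its coefficients.

\subsection{The first eigenfunction}
From now on $(\lambda,u):=(\lambda_1,u_1)$.

\begin{theorem}[{\cite[Theorem 1.1]{BZ23}, \cite[Theorem 1.1]{CLM24}}]\label{thm:known}
The problem \eqref{eq:EVP} has a unique solution, and $u\in C^\infty(\Omega)\cap C^{1,1}(\bar\Omega)$.
\end{theorem}

By Hopf's lemma $du\neq0$ on $\partial\Omega$. Hence $u/\rho$ is positive and Lipschitz on $\bar\Omega$ for any smooth defining function $\rho$.

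\subsection{Schur complements and adapted frames}
Let $M$ be a Hermitian form on $\C^n$ whose restriction $A$ to $\C^{n-1}\times\{0\}$ is positive definite. Its Schur complement is
$$
S:=\min_{b\in\C^{n-1}}M(b,1)=\det M/\det A .
$$
Consequently, for fixed $J\geq0$,
\begin{equation}\label{eq:monotone}
S-J/\det A\ \text{ is a nondecreasing function of } M .
\end{equation}
When $M$ is the complex Hessian of a function $v$, we write $A[v]$ and
$$
S[v]=v_{w\bar w}-\sum_{a,c<n}v_{w\bar c}A[v]^{\bar ca}v_{a\bar w}.
$$
A \emph{shear} is a map $\Sigma_b(z,w):=(z+b(w),w)$ with $b$ holomorphic. We have $A[v\circ\Sigma_b]=A[v]\circ\Sigma_b$ and $S[v\circ\Sigma_b]=S[v]\circ\Sigma_b$.

Let $\mathcal B_k$ be the space of holomorphic polynomials $b:\C\to\C^{n-1}$ of degree at most $k$ with $b(0)=0$. Let $\mathcal H_k$ be the space of pluriharmonic polynomials $\Re(P_0(w)+z\cdot P_1(w))$ with $\deg P_0\leq2k$ and $\deg P_1\leq k$. It is stable under composition with $\Sigma_b$ for $b\in\mathcal B_k$.

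Assume now that $M>0$. For an $n\times n$ matrix $X$ with columns $X_i$, set $\langle M,X\rangle:=\sum M(X_i)$ and $|X|^2:=\sum|X_i|^2$. The arithmetic-geometric inequality gives the following form of Gaveau's formula \cite{Gav77}:
\begin{equation}\label{eq:Gaveau}
\langle M,X\rangle\geq n(\det M)^{1/n}|\det X|^{2/n}.
\end{equation}
The \emph{adapted frame} of $M$ is the matrix
\begin{equation}\label{eq:frame}
X=\begin{pmatrix}T&b\\0&1\end{pmatrix},\qquad T:=\sqrt S\,A^{-1/2},
\end{equation}
where $b$ minimizes $M(b,1)$. Its columns are $M$-orthogonal and have squared length $S$. Hence, for this matrix, both sides of \eqref{eq:Gaveau} are equal to $nS$.

\subsection{The small perturbation theorem of O. Savin}
Let $\mathcal E(P,y,\zeta)$ be a function of a real symmetric matrix $P$, a real number $y$ and a point $\zeta$ of the unit ball. Assume that $\mathcal E$ is nondecreasing in $P$ and that $\mathcal E(0,0,\zeta)=0$. Assume also that, for $|P|,|y|\leq\delta$, it is uniformly elliptic and bounded in $C^2$. By \cite[Theorem 1.1]{Sav07}, any solution of $\mathcal E(D^2y,y,\zeta)=0$ with $|y|\leq c$ has $C^{2,\beta}$ norm at most $\delta$ on the half ball. Here $c,\beta>0$ depend only on the dimension and on the constants in these assumptions.

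\begin{lem}\label{lem:interior}
Let $N\geq4$ and let $V_0$ be smooth and strictly plurisubharmonic on a closed ball. Let $v_j$ be smooth plurisubharmonic solutions of $\det((v_j)_{k\bar l})=(\alpha_j-\gamma_jv_j)^n$ in this ball. Assume that $\alpha_j\to\det((V_0)_{k\bar l})^{1/n}$ and $\gamma_j\to0$ in $C^N$, and that $v_j\to V_0$ uniformly. Then $v_j\to V_0$ in $C^N$ on compact subsets of the open ball.
\end{lem}

\begin{proof}
By the implicit function theorem, for large $j$ the same equation has a solution $V_j$ equal to $V_0$ on the sphere, and $V_j\to V_0$ in $C^{4,1/2}$. Extend $\det$ to all Hermitian matrices as the product of the positive parts of the eigenvalues. Savin's theorem then applies to $v_j-V_j$, with $\delta$ small and constants independent of $j$. Thus $(v_j)$ is locally bounded in $C^{2,\beta}$ and the equation is locally uniformly elliptic. By Schauder theory $(v_j)$ is locally bounded in $C^{N+1}$, which proves the lemma.
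\end{proof}

\subsection{A Grushin type operator}
Set
$$
\kappa:=\frac{n+2}2,\qquad c_n:=\frac4{(n+1)(n+2)},\qquad V:=|z|^2+c_nx^{n+2}.
$$
Then $\det(V_{j\bar k})=x^n$, and the linearization of $S[v]-x^n/\det A[v]$ at $V$ is
$$
\G\phi:=\phi_{w\bar w}+x^n\sum_{a<n}\phi_{a\bar a}.
$$
Let $d_r(z,w):=(r^\kappa z,rw)$. Accordingly we give weight $1$ to $w,\bar w$ and weight $\kappa$ to $z_a,\bar z_a$. The weight of a monomial is a multiple of $1/2$, and $\G$ lowers it by $2$. Finally let $B_r:=\{|x|\leq r,\,|t|\leq r,\,|z|\leq r\}$ and $B_r^+:=B_r\cap\{x\geq0\}$.

\begin{lem}\label{lem:Grushin}
For every $m$ there are $N$ and $C$ with the following property. Let $\phi$ be continuous on $B_{1/2}^+$ and $C^2$ in its interior. If $\sup|\phi|$ and the $C^{N-1}$ norms of $\G\phi$ and $\phi|_{x=0}$ are at most $K$, then $\Vert\phi\Vert_{C^m(B_{1/4}^+)}\leq CK$.
\end{lem}

\begin{proof}
Subtracting $\phi|_{x=0}$, we may assume that it vanishes. Let $r\leq1/2$ and $K_0:=\sup_{B_r^+}(|\phi|+|\G\phi|)$. Comparison with the barriers
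$$
\pm K_0\big(C_1|t-t_0|^2+C_1|z-z_0|^2+C_2(3x-x^2)\big),\qquad C_2\gg C_1\gg1,
$$
gives $|\phi|\leq CK_0x$ on any smaller box. Near a point at height $x_0$, the operator $\G$ becomes uniformly elliptic after the dilation $d_{x_0}$. The interior gradient estimate then yields $|\nabla_w\phi|\leq CK_0$ and $|\nabla_z\phi|\leq CK_0x^{1-\kappa}$. Since $\min(x,x^{1-\kappa}h)\leq h^{1/\kappa}$ for $h>0$, we obtain
$$
\Vert\phi\Vert_{C^{1/\kappa}(B_{r'}^+)}\leq C(r,r')K_0\qquad\text{for } r'<r .
$$
The problem is invariant under translations in $(t,z)$. Applying this estimate repeatedly to incremental quotients, as in \cite[Section 5.3]{CC95}, we bound the derivatives in $(t,z)$ up to any given order, provided $N$ is large. The other derivatives are then bounded inductively by means of the identity $\phi_{xx}=4\G\phi-\phi_{tt}-4x^n\sum\phi_{a\bar a}$.
\end{proof}

\section{A regularity theorem for flat solutions}

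Given a smooth function $g(t,z)$, we set $D_r:=B_r\cap\{x>g\}$ and $\Gamma:=B_1\cap\{x=g\}$. The restriction of a function $v$ to $\Gamma$, viewed as a function of $(t,z)$, is denoted by $v_\Gamma$.

Let $v\in C^0(\bar D_1)$ be smooth and plurisubharmonic in $D_1$. We say that $v$ is an \emph{$(\e,N)$-flat solution} if there are smooth functions $\alpha,\gamma$ on $B_1$ such that
\begin{equation}\label{eq:flat1}
\left\lbrace
\begin{array}{lcl}
\det(v_{j\bar k})^{1/n}=\alpha-\gamma v>0 & \textnormal{in} & D_1,\\
\alpha-\gamma v=0 & \textnormal{on} & \Gamma,
\end{array}
\right.
\end{equation}
and
\begin{equation}\label{eq:flat2}
\Vert v-V\Vert_{C^0(\bar D_1)}+\Vert v_\Gamma-|z|^2\Vert_{C^N}+\Vert g\Vert_{C^N}+\Vert\alpha-x\Vert_{C^N}+\Vert\gamma\Vert_{C^N}<\e .
\end{equation}

\begin{theorem}\label{thm:flat}
For every $m\geq2$ there are $N$ and $\e>0$, depending only on $n$ and $m$, such that every $(\e,N)$-flat solution belongs to $C^m(\bar D_{1/2})$.
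\end{theorem}

The idea is to approximate $v$ to high order by polynomials, on thin boxes which follow a holomorphic disc through a boundary point. The disc is corrected at each scale.

\subsection{The boundary barrier}

\begin{lem}\label{lem:barrier}
For every $K\geq1$ there are $\eta\in(0,1/2)$ and $C>0$, depending only on $n$ and $K$, with the following property. Let $\Vert g\Vert_{C^2}\leq\eta$. Let $v\in C^0(\bar D_1)$ be smooth and strictly plurisubharmonic in $D_1$, and set $J:=\det(v_{j\bar k})$. Assume that $v=W+\nu\phi$, where $W\in C^2(B_1)$ and $0<\nu\leq\eta$, and that
$$
|A[W]-I|+\sum_{a<n}|W_{a\bar w}|\leq\eta,\qquad\big|S[W]-J/\det A[W]\big|\leq K\nu\quad\text{in }D_1 .
$$
If $J$, $|\phi|$ and $\Vert\phi_\Gamma\Vert_{C^2}$ are at most $K$, then $|\phi-\phi_\Gamma|\leq C(x-g)$ in $D_{1/2}$.
\end{lem}

\begin{proof}
Let $|t_0|,|z_0|\leq1/2$, $y:=x-g$ and
$$
\chi^\pm:=\phi_\Gamma\pm\big(8K|t-t_0|^2+8K|z-z_0|^2+\Lambda(3y-y^2)\big).
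$$
If $\Lambda\geq2K$, then $\chi^-\leq\phi\leq\chi^+$ on $\partial D_1$. Set $\mathcal F:=S-J/\det A$, with $J$ regarded as a given function. Then $\mathcal F[v]=0$ and
$$
\mathcal F[W+\nu\chi^\pm]=\mathcal F[W]+\nu\Big(\chi^\pm_{w\bar w}+J\sum_{a<n}\chi^\pm_{a\bar a}+O(\eta)\Big),
$$
where the constant in $O(\eta)$ depends on $n,K,\Lambda$. Since $(3y-y^2)_{w\bar w}=-1/2+O(\eta)$, we get $\pm\mathcal F[W+\nu\chi^\pm]<0$ by choosing first $\Lambda$ large and then $\eta$ small. By \eqref{eq:monotone}, $\phi-\chi^+$ has no interior maximum and $\phi-\chi^-$ has no interior minimum. Hence $\chi^-\leq\phi\leq\chi^+$ in $D_1$. It remains to take $(t,z)=(t_0,z_0)$.
\end{proof}

\subsection{Approximation by polynomials}
Fix an integer $k\geq n+2$ and set $s:=k+1/4$. Take $N>s$ so large that Lemma \ref{lem:Grushin} gives $C^{k+1}$ bounds.

Let $v$ be an $(\e,N)$-flat solution and $\zeta_0=(z_0,w_0)\in\Gamma\cap B_{1/2}$. We replace $v$ by $v(\zeta_0+\cdot)-v(\zeta_0)-2\Re(z\cdot\bar z_0)$ and change $g,\alpha,\gamma$ accordingly. Then \eqref{eq:flat1} and \eqref{eq:flat2} hold on $B_{1/2}$ with $C\e$ in place of $\e$, and $g$, $v$, $\alpha$ vanish at the origin.

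We consider triples $(b,H,P)$, where $b\in\mathcal B_k$, $H\in\mathcal H_k$ vanishes at $0$, and $P$ is a real polynomial whose monomials have weights in $[2\kappa,k]$. A small triple defines a polynomial $W$ and a residual $R$ by
$$
W\circ\Sigma_b=V+P+H,\qquad R:=S[W]-(\alpha-\gamma W)^n/\det A[W].
$$
The monomials of $P_{a\bar w}$ have weight at least $n/2$, and $\alpha-\gamma W$ vanishes at $0$. Therefore
\begin{equation}\label{eq:noLow}
R\circ\Sigma_b\ \text{ has no Taylor monomial of weight less than $n$ at }0 .
\end{equation}
We say that the triple is \emph{$r$-accurate} if
$$
|v-W|\leq r^s\quad\text{and}\quad|R|\leq r^{s-2}\qquad\text{on }\ \Sigma_b(d_rB_1)\cap\{x\geq g\}.
$$

\begin{prop}\label{prop:step}
There are $\theta,\delta_0\in(0,1)$ and $C_1>0$, depending only on $n,k,N$, with the following property. Assume that $\e,r\leq\delta_0$ and that $(b,H,P)$ is $r$-accurate with norm at most $\delta_0$. Then there is a $\theta r$-accurate triple at distance at most $C_1r^{1/4}$ from it.
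\end{prop}

\begin{proof}
The constants $\theta$ and $C_1$ will be specified below in terms of $n,k,N$. If no $\delta_0$ works, there is a sequence of counterexamples along which $\e$, $r$ and $(b,H,P)$ tend to $0$. We omit the index and pass freely to subsequences.

\smallskip
{\bf Step 1 :} \emph{Linearization.} Set
$$
\tilde v:=r^{-2\kappa}(v\circ\Sigma_b-H)\circ d_r,\qquad\tilde W:=V+r^{-2\kappa}P\circ d_r .
$$
The function $\tilde v$ is defined on a domain $\{x>\tilde g\}$, where it solves \eqref{eq:flat1} with
$$
\tilde\alpha=r^{-1}\big(\alpha\circ\Sigma_b-(\gamma\circ\Sigma_b)H\big)\circ d_r,\qquad\tilde\gamma=r^{n+1}\gamma\circ\Sigma_b\circ d_r .
$$
Since $g$, $\alpha$ and $H$ vanish at $0$, we have $\tilde g\to0$, $\tilde\alpha\to x$ and $\tilde\gamma\to0$ in $C^N$. Moreover $\tilde W\to V$ as polynomials.

Write $\tilde v=\tilde W+\nu\phi$ with $\nu:=r^{s-2\kappa}\to0$. The residual of $\tilde W$ in the rescaled equation is $\nu\tilde R$, where $\tilde R:=r^{2-s}R\circ\Sigma_b\circ d_r$. By assumption $|\phi|\leq1$ and $|\tilde R|\leq1$ on $B_1\cap\{x\geq\tilde g\}$. The derivatives of order $N$ of $\tilde R$ and of $\phi_\Gamma$ are $O(r^{N-s})$. By interpolation, $\tilde R$ and $\phi_\Gamma$ are bounded in $C^N$ by a constant depending only on $n$ and $N$. We may assume that they converge in $C^{N-1}$, and we call $R_\infty$ the limit of $\tilde R$.

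By Lemma \ref{lem:interior}, $\tilde v\to V$ in $C^N_{loc}$ in the interior of $B_1^+$. Subtracting the equations of $\tilde v$ and $\tilde W$, we get $\tilde\G\phi=-\tilde R$, where $\tilde\G$ is a linear operator whose coefficients converge in $C^1_{loc}$ to those of $\G$. The interior Schauder estimates and Lemma \ref{lem:barrier} now show that $\phi$ converges, uniformly up to the boundary in $B_{1/2}$, to a function $\phi_\infty$ with $\G\phi_\infty=-R_\infty$ and $\phi_\infty(0)=0$.

By Lemma \ref{lem:Grushin}, $\phi_\infty$ is bounded in $C^{k+1}(B_{1/4}^+)$. Let $T$ be the sum of its Taylor monomials at $0$ of weight at most $k$. For $\theta\leq1/8$ we have
\begin{equation}\label{eq:Taylor}
|\phi_\infty-T|\leq C\theta^{k+1/2},\qquad|\G T+R_\infty|\leq C\theta^{k-3/2}\qquad\text{on }d_\theta B_2^+,
\end{equation}
and $\Vert T\Vert\leq C$, where $C=C(n,k,N)$. We fix $\theta$ so that $C\theta^{1/4}\leq1/2$.

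\smallskip
{\bf Step 2 :} \emph{The new triple.} Let $T_0$ be the part of $T$ of weight less than $2\kappa$. It is affine in $z$, and $\G T_0=0$ by \eqref{eq:noLow}. Hence it is harmonic in $w$, and
$$
T_0=H_*-2\Re\big(z\cdot\overline{b_*(w)}\big),
$$
where $H_*\in\mathcal H_k$ vanishes at $0$ and has weights less than $2\kappa$, and $b_*\in\mathcal B_k$ has degree less than $\kappa$. Set $\beta(w):=\nu r^\kappa b_*(w/r)$ and
$$
b':=b+\beta,\quad H':=H\circ\Sigma_\beta+r^sH_*\circ d_r^{-1},\quad P':=P+r^s(T-T_0)\circ d_r^{-1}.
$$
This triple is at distance at most $C_1r^{s-k}=C_1r^{1/4}$ from $(b,H,P)$. In the rescaled variables, it corresponds to the polynomial
$$
\tilde W'=\big(\tilde W+\nu(H_*+T-T_0)\big)\circ\Sigma_{-\nu b_*}.
$$
Since $\tilde W\to V$, we have $\tilde W'=\tilde W+\nu T+o(\nu)$ in $C^2(B_1)$. Thus $\tilde v-\tilde W'=\nu(\phi-T+o(1))$, and the residual of $\tilde W'$ is $\nu(\tilde R+\G T+o(1))$. The new box $\Sigma_{\nu b_*}(d_\theta B_1)$ is eventually contained in $d_\theta B_2$. By \eqref{eq:Taylor}, the triple $(b',H',P')$ is eventually $\theta r$-accurate, which is a contradiction.
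\end{proof}

\subsection{Proof of Theorem \ref{thm:flat}}
Choose $k$ so that $L:=(s-2)/\kappa\geq4n(m+1)$. Then $N\geq2(m+1)$. Choose $r_0\leq\delta_0$ such that $C_1\sum_{i\geq0}(\theta^ir_0)^{1/4}\leq\delta_0$. If $\e$ is small, the zero triple is $r_0$-accurate. By Proposition \ref{prop:step}, for every $i$ there is a $\theta^ir_0$-accurate triple of norm at most $\delta_0$.

Since $\zeta_0$ is arbitrary, it is enough to bound the derivatives of $v$ of order at most $m+1$ at the point $\zeta:=(0,d)$, uniformly in $\zeta_0$ and in small $d>0$.

Let $r$ be the smallest of the numbers $\theta^ir_0$ with $r^\kappa\geq4d$, and take an $r$-accurate triple as above. Its box contains the ball of center $\zeta$ and radius $d/2$. Hence $|v-W|+|R|\leq Cd^L$ on this ball. Moreover $(\alpha-\gamma W)(\zeta)$ lies between $d/2$ and $2d$. It follows that $S[W](\zeta)$ is comparable to $d^n$, so the eigenvalues of $(W_{j\bar k}(\zeta))$ lie between $d^n/C$ and $C$.

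Let $\Psi$ be a complex affine map such that $\Psi(0)=\zeta$ and the complex Hessian of $W\circ\Psi$ at $0$ is $d^{4n}I$. Its singular values lie between $d^{2n}/C$ and $Cd^{3n/2}$. Let $h$ be the pluriharmonic part of the second order Taylor polynomial of $W$ at $\zeta$. On the unit ball, set
$$
\hat W:=d^{-4n}(W-h)\circ\Psi,\qquad\hat v:=d^{-4n}(v-h)\circ\Psi .
$$
Then $\hat W=|\cdot|^2+O(d^{n/2})$ in $C^N$, and $|\hat v-\hat W|\leq Cd^{L-4n}$. Furthermore $\det(\hat v_{j\bar k})=(\hat\alpha-\hat\gamma\hat v)^n$, where
$$
\hat\alpha=\frac{(\alpha-\gamma h)\circ\Psi}{\det(W_{j\bar k}(\zeta))^{1/n}}\to1,\qquad\hat\gamma=\frac{d^{4n}\,\gamma\circ\Psi}{\det(W_{j\bar k}(\zeta))^{1/n}}\to0
$$
in $C^N$ as $d\to0$, uniformly in $\zeta_0$.

By Lemma \ref{lem:interior}, $\hat v-\hat W$ is bounded in $C^N$ on the half ball for small $d$. By interpolation, its derivatives of order $i\leq m+1$ at $0$ are $O(d^{(L-4n)/2})$. Therefore
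$$
|D^i(v-W)(\zeta)|\leq Cd^{\,4n-2ni+(L-4n)/2}\leq C .
$$
The derivatives of $W$ are uniformly bounded, so the theorem is proved. \qed

\section{The regularity criterion}

Fix $q\in\partial\Omega$. Since $u\in C^{1,1}(\bar\Omega)$, a holomorphic change of coordinates modifies $Q_\zeta$ by a fixed form with zero Hermitian part, up to an error which tends to $0$ as $\zeta\to q$. Thus condition $(3)$ of Theorem \ref{thm:criterion} does not depend on the coordinates.

We choose holomorphic coordinates centered at $q$ in which $\Omega=\{\rho<0\}$, with
$$
\rho=G(t,z)-x,\qquad G(0)=0,\quad dG(0)=0,\quad G(0,z)=|z|^2+O(|z|^3).
$$
After a dilation $(z,w)\mapsto(cz,c^2w)$ and multiplication of $u$ by a positive constant, we have
\begin{equation}\label{eq:local}
u=h\rho,\qquad\det(u_{j\bar k})^{1/n}=-Fu=:\Theta,\qquad h(0)=F(0)=1,
\end{equation}
where $h$ is Lipschitz, $F$ is smooth and $\Theta$ is $C^{1,1}$. Throughout this section, $\xi$ belongs to $T_q^\C=\C^{n-1}\times\{0\}$, and $\mathcal L_q(\xi)=|\xi|^2$. We write $\zeta_\pm:=\zeta\pm\xi$ and
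$$
\Delta_\xi u(\zeta):=\tfrac12\big(u(\zeta_+)+u(\zeta_-)\big)-u(\zeta).
$$

\subsection{The upper tangential estimate}
Let $U$ be a ball centered at $0$, so small that $\Delta_\xi\rho\geq|\xi|^2/2$ whenever $\zeta_\pm\in\bar U$. Set
$$
\mathcal K:=\{(\zeta,\xi):\ \zeta_\pm\in\bar\Omega\cap\bar U\}.
$$
If $(\zeta,\xi)\in\mathcal K$ and $\xi\neq0$, then the open segment $(\zeta_-,\zeta_+)$ lies in $\Omega$, and $|\xi|^2\leq2|\rho(\zeta)|$. Let $\psi:=|\zeta|^2-C\rho_0$, where $\rho_0$ is a strictly plurisubharmonic defining function and $C$ is large. Then
$$
\psi(0)=0,\qquad(\psi_{j\bar k})\leq-I,\qquad\psi\geq|\zeta|^2+|\rho|\quad\text{on }\bar\Omega\cap\bar U .
$$

\begin{lem}\label{lem:bdry}
There is a constant $C_U$ such that, if $(\zeta,\xi)\in\mathcal K$ and one of the points $\zeta_\pm$ belongs to $\partial\Omega\cup\partial U$, then
$$
\big|\Delta_\xi u(\zeta)-|\xi|^2\big|\leq C_U\sqrt{\psi(\zeta)}\,|\xi|^2 .
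$$
\end{lem}

\begin{proof}
Set $a:=|\zeta|+|\xi|$, so that $a\leq3\sqrt{\psi(\zeta)}$. If one of the points is on $\partial U$, then $a$ is bounded from below and the estimate follows from $u\in C^{1,1}$. Suppose that one of them is on $\partial\Omega$. Since $|\nabla_z\rho|\leq Ca$ on the segment, we have $|\rho(\zeta_\pm)|\leq Ca|\xi|$. Therefore
$$
\Delta_\xi u(\zeta)=h(\zeta)\Delta_\xi\rho(\zeta)+\frac12\sum_\pm\big(h(\zeta_\pm)-h(\zeta)\big)\rho(\zeta_\pm)=(1+O(a))|\xi|^2,
$$
as required.
\end{proof}

\begin{prop}\label{prop:upper}
We have $\limsup_{\zeta\to0}Q_\zeta(\xi)\leq|\xi|^2$.
\end{prop}

\begin{proof}
Fix $\e>0$ and consider $\Delta_\xi u(\zeta)-(1+\e+\Lambda\psi(\zeta))|\xi|^2$ on $\mathcal K$. Suppose that its maximum is positive. If $\Lambda$ is large, Lemma \ref{lem:bdry} shows that $\zeta_\pm\in\Omega\cap U$ at a maximum point, and clearly $\xi\neq0$. Let $M_\pm$ and $M$ be the complex Hessians of $u$ at $\zeta_\pm$ and $\zeta$. Differentiating twice in $\zeta$, we get
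$$
M\geq\tfrac12(M_++M_-)+\Lambda|\xi|^2I .
$$
By Minkowski's determinant inequality, $\Delta_\xi\Theta(\zeta)\leq-\Lambda|\xi|^2$. This is impossible for large $\Lambda$, because $\Theta\in C^{1,1}$. Hence the function is nonpositive, and $Q_\zeta(\xi)\leq(1+\e+\Lambda\psi(\zeta))|\xi|^2$. We let $\zeta\to0$ and then $\e\to0$.
\end{proof}

\subsection{The lower tangential estimate}

\begin{prop}\label{prop:lower}
If \eqref{eq:crit} holds, then $\lim_{\zeta\to0}Q_\zeta(\xi)=|\xi|^2$.
\end{prop}

\begin{proof}
The forms $Q_\zeta$ are bounded, so all limits below are uniform for $|\xi|\leq1$. Set $\sigma:=1-2/n$ and choose $\e_0>0$ with $Q_*^h(\xi)\geq(\sigma+5\e_0)|\xi|^2$. By Proposition \ref{prop:upper}, $Q_*(\xi)\leq|\xi|^2$. Hence every convex combination $Q$ of $Q_*$ and $|\xi|^2$ satisfies
$$
Q(\xi)\leq|\xi|^2,\qquad Q^h(\xi)\geq(\sigma+5\e_0)|\xi|^2 .
$$
We will prove for such a form $Q$ that
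\begin{equation}\label{eq:improve}
\liminf_{\zeta\to0}Q_\zeta\geq Q-\frac{\e_0}2|\cdot|^2\quad\Longrightarrow\quad\liminf_{\zeta\to0}Q_\zeta\geq Q .
\end{equation}
The proposition follows by going from $Q_*$ to $|\xi|^2$ in finitely many steps.

Assume the left hand side of \eqref{eq:improve}. We shrink $U$ so that in $\Omega\cap U$
\begin{equation}\label{eq:apriori}
Q(\xi)-\e_0|\xi|^2\leq Q_\zeta(\xi)\leq(1+\e_0)|\xi|^2 .
\end{equation}
In particular $\e_0I\leq A[u]\leq(1+\e_0)I$ there. Fix $\e>0$ and consider on $\mathcal K$ the function
$$
Z(\zeta,\xi):=\Delta_\xi u(\zeta)-Q(\xi)+\beta(\zeta)|\xi|^2,\qquad\beta:=\e+\e_0\log(1+\Lambda\psi).
$$
We claim that $Z\geq0$ when $\Lambda$ is large. This gives $Q_\zeta(\xi)\geq Q(\xi)-\beta(\zeta)|\xi|^2$, and \eqref{eq:improve} follows.

Suppose that $Z$ has a negative minimum at $(\zeta,\xi)$. Then $\xi\neq0$. For large $\Lambda$ we have $\beta\geq C_U\sqrt\psi$ on $\bar\Omega\cap\bar U$, so Lemma \ref{lem:bdry} gives $\zeta_\pm\in\Omega\cap U$. By \eqref{eq:apriori} we also have $\beta(\zeta)<\e_0$, hence $1+\Lambda\psi(\zeta)<3$.

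Let $M_\pm,M$ be as before, and let $X_\pm$ be the adapted frames of $M_\pm$. The subscript $\pm$ will denote quantities evaluated at $\zeta_\pm$. Set
$$
X:=\tfrac12(X_++X_-),\qquad Y:=\tfrac12(X_+-X_-),
$$
$$
E:=\tfrac12\big(\langle M_+,X_+\rangle+\langle M_-,X_-\rangle\big)-\langle M,X\rangle .
$$

\smallskip
{\bf Step 1 :} \emph{A lower bound for $E$.} The last row of $Y$ vanishes. Hence $\tau\mapsto Z(\zeta+X\tau,\xi+Y\tau)$ is defined near $0\in\C^n$ and has a minimum there. Applying $\sum\partial^2/\partial\tau_i\partial\bar\tau_i$, we get
$$
0\leq E-(\sigma+4\e_0)|Y|^2+|\xi|^2\langle(\beta_{j\bar k}),X\rangle+2|\xi|\,|\partial\beta\circ X|\,|Y| .
$$
The last term is at most $\e_0|Y|^2+\e_0^{-1}|\xi|^2|\partial\beta\circ X|^2$. On the other hand, at $\zeta$,
$$
\big(\beta_{j\bar k}+\e_0^{-1}\beta_j\beta_{\bar k}\big)=\frac{\e_0\Lambda}{1+\Lambda\psi}(\psi_{j\bar k})\leq-\frac{\e_0\Lambda}3I .
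$$
Therefore
\begin{equation}\label{eq:Elow}
E\geq(\sigma+3\e_0)|Y|^2+\frac{\e_0\Lambda}3|\xi|^2|X|^2 .
\end{equation}

\smallskip
{\bf Step 2 :} \emph{An upper bound for $E$.} In this step the constants $C$ do not depend on $\Lambda$. With $T_\pm$ as in \eqref{eq:frame}, set
$$
a_\pm:=(\det T_\pm)^{1/(n-1)},\qquad a:=\tfrac12(a_++a_-),\qquad p:=\frac{2(n-1)}n=1+\sigma .
$$
Changing $\xi$ to $-\xi$ if necessary, we may assume that $a_-\leq a_+$. We have $\langle M_\pm,X_\pm\rangle=nS_\pm=n\Theta_\pm a_\pm^p$. The function $\det^{1/(n-1)}$ is concave on positive matrices of size $n-1$. Together with \eqref{eq:Gaveau}, this gives $\langle M,X\rangle\geq n\Theta(\zeta)a^p$. Hence
\begin{equation}\label{eq:Esplit}
\frac En\leq\Theta_-\Big(\frac{a_+^p+a_-^p}2-a^p\Big)+\frac{\Theta_+-\Theta_-}2\,(a_+^p-a^p)+a^p\Delta_\xi\Theta(\zeta).
\end{equation}
The same concavity and the bounds on $A[u]$ give
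$$
\frac{a_+-a_-}2\leq\frac{a_-}{n-1}\operatorname{tr}\Big(T_-^{-1}\frac{T_+-T_-}2\Big)\leq a_-\sqrt{\frac{1+\e_0}{(n-1)S_-}}\;|Y|\leq C|Y| .
$$
Since $1\leq p<2$, the first term on the right of \eqref{eq:Esplit} is at most
$$
\Theta_-\frac{p(p-1)}2a_-^{p-2}\Big(\frac{a_+-a_-}2\Big)^2\leq\frac{p(p-1)(1+\e_0)}{2(n-1)}|Y|^2=\frac{\sigma(1+\e_0)}n|Y|^2 .
$$
Since $|X|\geq\max(1,a)$ and $\Theta\in C^{1,1}$, the other two terms are at most $C|\xi||X||Y|$ and $C|\xi|^2|X|^2$. Thus
$$
E\leq(\sigma+2\e_0)|Y|^2+C|\xi|^2|X|^2 .
$$
This contradicts \eqref{eq:Elow} when $\Lambda$ is large.
\end{proof}

\subsection{Construction of flat rescalings}
Proposition \ref{prop:lower} only controls second derivatives in the variables $z$. We show that this is enough to reach the hypothesis of Theorem \ref{thm:flat}. A \emph{rescaling} of $u$ is a function
$$
v=\ell^{-2}u\circ\Phi-H,\qquad\Phi(z,w)=(\ell z+b(w),\,rw),
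$$
where $r,\ell>0$, $b\in\mathcal B_{n+3}$ and $H\in\mathcal H_{n+3}$. We attach to it the numbers
$$
\mu:=r^{n+2}/\ell^2,\qquad\delta:=(r+\ell+\Vert b\Vert)^2/r .
$$
By \eqref{eq:local},
\begin{equation}\label{eq:rescaled}
\det(v_{j\bar k})=\mu\,(r^{-1}\Theta\circ\Phi)^n .
\end{equation}

\begin{prop}\label{prop:flat}
Assume that $\lim_{\zeta\to0}Q_\zeta(\xi)=|\xi|^2$ for all $\xi\in T_q^\C$. Then, for every $\e>0$ and every $N$, some rescaling of $u$ is an $(\e,N)$-flat solution.
\end{prop}

\begin{proof}
We may assume that $N\geq n+5$. Along any sequence of rescalings with $\delta\to0$, the following holds on bounded sets. The domain is $\{x>g\}$ with $g\to0$ in $C^N$, and
\begin{equation}\label{eq:delta}
r^{-1}\Theta\circ\Phi\to x,\qquad D_z^2(v-|z|^2)\to0\qquad\text{uniformly}.
\end{equation}
Indeed $G$ and $u+x$ vanish to second order at $0$, and $D_z^2v=(D_z^2u)\circ\Phi$.

Let $\eta$ be given by Lemma \ref{lem:barrier} for $K=2$. We call a rescaling \emph{good} if
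$$
\Vert v-|z|^2\Vert_{C^0(\bar D_1)}\leq\eta,\qquad\Vert v_\Gamma-|z|^2\Vert_{C^N}\leq\eta,\qquad\mu\leq\eta .
$$

\smallskip
{\bf Step 1 :} \emph{There are good rescalings with $\delta$ arbitrarily small.} Take $\ell=\Lambda r$, $b=0$ and $H=-rx/\ell^2$, so that $v=\ell^{-2}(u+x)\circ\Phi$. Since $u+x=G$ on $\partial\Omega$, we have $v_\Gamma=|z|^2+O(\Lambda^{-1}+\ell)$ in $C^N$. The gradient of $u+x$ is $O(\ell)$ on $\Phi(D_1)$, so $|v-v_\Gamma|\leq C/\Lambda$. We fix $\Lambda$ large and let $r\to0$.

\smallskip
{\bf Step 2 :} \emph{Limits of good rescalings.} Let $v_j$ be good rescalings with $\delta_j\to0$ and $\mu_j\to\mu$. We claim that a subsequence converges, uniformly up to the boundary in $B_{1/2}$, to a function
\begin{equation}\label{eq:limit}
v_\infty=|z|^2+2\Re(z\cdot p(w))+e(w),\qquad p_{w\bar w}=0,\quad e_{w\bar w}=|p_{\bar w}|^2+\mu x^n .
\end{equation}

Set $O:=\{0<x<1,\ |t|<1\}\subset\C$, $e_j:=v_j(0,\cdot)$ and $p_j:=\partial_zv_j(0,\cdot)$. By \eqref{eq:delta},
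$$
v_j=|z|^2+2\Re(z\cdot p_j)+e_j+o(1)
$$
on compact subsets of $\C^{n-1}\times O$. In particular $e_j$ and $p_j$ are locally bounded. Fix a closed disc $\mathbb D\subset O$, and let $\mathcal P$ denote harmonic extension from $\partial\mathbb D$. Since $v_j(z,\cdot)$ is subharmonic, we have
$$
2\Re\big(z\cdot(p_j-\mathcal Pp_j)\big)\leq C+o(1)\qquad\text{on }\mathbb D,
$$
for $z$ in any bounded set, with $C$ independent of that set. Hence $p_j-\mathcal Pp_j\to0$ uniformly on $\mathbb D$. Along a subsequence, $p_j$ therefore converges locally uniformly in $O$ to a harmonic map $p$.

Write $p=P-\bar\beta$ with $P$ and $\beta$ holomorphic in $O$, and set
$$
\hat v_j:=\big(v_j-2\Re(z\cdot P)\big)\circ\Sigma_\beta-\mu c_nx^{n+2},\qquad\hat e_j:=e_j-|\beta|^2-\mu c_nx^{n+2}.
$$
Then $\hat v_j=|z|^2+\hat e_j+o(1)$. By \eqref{eq:rescaled} and \eqref{eq:delta}, $S[\hat v_j]\to0$ locally uniformly. Since $(\hat v_j)_{w\bar w}\geq S[\hat v_j]$, we get $\hat e_j\leq\mathcal P\hat e_j+o(1)$ on $\mathbb D$.

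For the reverse inequality, fix $c>0$ and consider $\hat v_j-\mathcal P\hat e_j-c|w|^2$ on $\{|z|\leq1\}\times\mathbb D$. For large $j$ its Schur complement is negative, so it has no interior minimum. It is larger on $|z|=1$ than on $z=0$. Its minimum is thus attained over $\partial\mathbb D$, which gives $\hat e_j\geq\mathcal P\hat e_j-2c-o(1)$. Hence $\hat e_j-\mathcal P\hat e_j\to0$, and a subsequence of $(\hat e_j)$ converges locally uniformly to a harmonic function.

This proves \eqref{eq:limit} in the interior. Lemma \ref{lem:barrier}, with $W=|z|^2$ and $\nu=\eta$, shows that the convergence is uniform up to the boundary.

\smallskip
{\bf Step 3 :} \emph{Passing to a smaller scale.} The boundary values of $p$ and $e$ are bounded in $C^{N-1,1}$. By Schauder theory in the plane, $p$ and $e$ are bounded in $C^{n+4}$ near $0$. Here and in the rest of this step, the constants depend only on $n$ and $N$. By Taylor's formula,
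$$
p=P_*-\bar b_*+O(|w|^{n+4}),
$$
with $b_*\in\mathcal B_{n+3}$ and $P_*$ a holomorphic polynomial of degree at most $n+3$. By \eqref{eq:limit}, the Taylor polynomial of degree $n+3$ of $e-|b_*|^2-\mu c_nx^{n+2}$ is harmonic. Therefore
\begin{equation}\label{eq:normal}
v_\infty\circ\Sigma_{b_*}=|z|^2+\mu c_nx^{n+2}+H_*+O(|w|^{n+4})
\end{equation}
near $0$, with $H_*\in\mathcal H_{n+3}$ and $\Vert b_*\Vert+\Vert H_*\Vert\leq C$.

For small $\tau>0$ and $0<\ell_*\leq\tau$, the functions
$$
v_j'(z,w):=\ell_*^{-2}\,(v_j\circ\Sigma_{b_*}-H_*)(\ell_*z,\tau w)
$$
are again rescalings of $u$, with
$$
\mu_j'=\mu_j\tau^{n+2}/\ell_*^2,\qquad\delta_j'\leq C_0\tau\,\delta_j .
$$
The derivatives of order $N$ of $(v_j')_\Gamma$ are $O(\tau^N/\ell_*^2)$. By \eqref{eq:normal} and interpolation, we obtain for large $j$
\begin{equation}\label{eq:zoom}
\Vert v_j'-|z|^2-\mu_j'c_nx^{n+2}\Vert_{C^0(\bar D_1)}+\Vert(v_j')_\Gamma-|z|^2\Vert_{C^N}\leq C_0\,\tau^{n+4}/\ell_*^2 .
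\end{equation}

\smallskip
{\bf Step 4 :} \emph{Increasing $\mu$.} Fix a small $\theta$ with $C_0\theta\leq\eta/2$. We claim that every good rescaling with $\mu\leq\theta\eta$ and $\delta$ small enough gives rise to a good rescaling with $\mu'=\mu/\theta$ and $\delta'\leq\delta$. Otherwise, take a sequence of counterexamples with $\delta_j\to0$, and apply Steps 2 and 3 with $\tau=\theta$ and $\ell_*^2=\theta^{n+3}$. Since $c_n\leq1/3$, \eqref{eq:zoom} shows that $v_j'$ is good for large $j$, a contradiction.

Starting from Step 1 and using this claim finitely many times, we obtain good rescalings with $\theta\eta<\mu\leq\eta$ and $\delta$ arbitrarily small.

\smallskip
{\bf Step 5 :} \emph{Conclusion.} Apply Steps 2 and 3 to a sequence of such rescalings, now with $\ell_*^2=\mu\tau^{n+2}$, where $\mu=\lim\mu_j\geq\theta\eta$. Then $\mu_j'\to1$, and the right hand side of \eqref{eq:zoom} is less than $\e/2$ if $\tau$ is small. Denote by $r,\ell,\Phi,H$ the data of $v_j'$. By \eqref{eq:rescaled}, $v_j'$ solves \eqref{eq:flat1} with
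\begin{equation}\label{eq:alphagamma}
\gamma=(\mu_j')^{1/n}\,\frac{\ell^2}r\,F\circ\Phi,\qquad\alpha=-\gamma H .
\end{equation}
We have $\ell^2/r\to0$ and $F\circ\Phi\to1$ in $C^N$, so $\gamma\to0$ in $C^N$. By \eqref{eq:delta}, the polynomials $-\ell^2H/r$ converge to $x$ uniformly on an open set. Their degree is bounded, so $\alpha\to x$ in $C^N$. Thus \eqref{eq:flat2} holds for large $j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}
Clearly $(1)$ implies $(2)$. If $(2)$ holds, then $Q_q$ has Hermitian part $\mathcal L_q$ on $T_q^\C$, so $(3)$ holds with $Q_*=Q_q$.

Assume $(3)$. By Propositions \ref{prop:lower} and \ref{prop:flat} and Theorem \ref{thm:flat}, for each $m$ the function $u$ is $C^m$ in some neighborhood of $q$ in $\bar\Omega$. The case $m=2$ shows that $(3)$ holds at all boundary points close to $q$. Applying the same argument at these points, for all $m$, we obtain $(1)$. \qed

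\subsection{An application}
We now prove Corollary \ref{cor:open}. Assume that $u\in C^\infty(\bar\Omega)$. Let $\Omega_j=\{\rho_j<0\}$ and $f_j$ be such that $\rho_j\to\rho_0$ and $f_j\to f$ in $C^\infty$ on a neighborhood of $\bar\Omega$. Let $(\lambda_j,u_j)$ be the corresponding solutions of \eqref{eq:EVP}. We extend $u_j$ and $u$ by $0$.

We first check that $u_j\to u$ uniformly. The sequence $(\lambda_j)$ is bounded, by the Rayleigh quotient formula and the monotonicity of the eigenvalue \cite[Section 5]{BZ23}. The comparison principle gives $C\rho_j\leq u_j\leq0$ in $\Omega_j$. By the gradient estimate \cite[Proposition 3.3]{BZ23}, the functions $u_j$ are then uniformly Lipschitz. Any limit point is a weak solution of \eqref{eq:EVP} with finite energy. Such a solution is unique \cite[Theorem 1.1]{LZ25}, so it is $u$.

Let $\e$ and $N$ be given by Theorem \ref{thm:flat} for $m=2$. By Proposition \ref{prop:flat}, at each point of $\partial\Omega$ there is an $(\e,N)$-flat rescaling of $u$. The interiors of finitely many of the sets $\Phi(B_{1/2})$ cover $\partial\Omega$. Keep the data $\Phi$ and $H$ of these rescalings, and replace $u$ by $u_j$. The functions $g$, $\alpha$, $\gamma$ and $v_\Gamma=-H_\Gamma$ converge in $C^N$ by \eqref{eq:alphagamma}, and $v$ converges uniformly. Hence the strict inequality \eqref{eq:flat2} persists for large $j$. Thus $u_j\in C^2(\bar\Omega_j)$, and $u_j\in C^\infty(\bar\Omega_j)$ by Theorem \ref{thm:criterion}.

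On the unit ball with $f\equiv1$, uniqueness gives $u=\chi(y)$ with $y=|\zeta|^2$, and $(\chi')^{n-1}(\chi'+y\chi'')=(-\lambda\chi)^n$. This equation is regular at $y=1$ because $\chi'(1)>0$, so $u$ is smooth up to the boundary. The case of convex domains follows from Theorem \ref{thm:convex}, which we prove next. \qed

\section{Convex domains in $\C^2$}

In this section $n=2$, $f\equiv1$ and $\Omega$ is strongly convex. We return to the standard coordinates.

\subsection{Log-concavity of the eigenfunction}
The next result is contained in \cite[Theorem 1.1]{CLMa26}. We include a short proof with adapted frames, in the spirit of \cite{Kor83,ALL97}.

\begin{prop}\label{prop:logconcave}
The function $\log(-u)$ is concave in $\Omega$.
\end{prop}

\begin{proof}
Set $U:=-u$ and, for $\zeta\in\Omega$,
$$
U^*(\zeta):=\max\Big\{\sqrt{U(\zeta_+)U(\zeta_-)}:\ \zeta_\pm\in\bar\Omega,\ \zeta_++\zeta_-=2\zeta\Big\}.
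$$
This function is upper semicontinuous and $U^*\geq U$. We have to show that $\theta:=\sup U^*/U$ equals $1$.

Write $u=h\rho$, where $\rho$ is a convex defining function. As $\zeta$ tends to $\partial\Omega$, strong convexity forces $\zeta_\pm-\zeta\to0$. Since $\sqrt{\rho(\zeta_+)\rho(\zeta_-)}\leq-\rho(\zeta)$ and $h$ is continuous and positive, it follows that $U^*/U\to1$.

Suppose that $\theta>1$. Then $\{U^*=\theta U\}$ is a nonempty compact subset of $\Omega$. For small $\e>0$, the function $U^*+\theta u+\e|\zeta|^2$ therefore has a local maximum in $\Omega$. Hence
\begin{equation}\label{eq:twopoint}
\sqrt{U(\zeta_+)U(\zeta_-)}+\theta u(\zeta)+\e|\zeta|^2,\qquad\zeta=\tfrac12(\zeta_++\zeta_-),
\end{equation}
has a local maximum at some $(\zeta_+,\zeta_-)\in\Omega\times\Omega$, where its first term equals $U^*(\zeta)$. At this point $\partial\log U(\zeta_+)=\partial\log U(\zeta_-)$. After a unitary change of coordinates, this covector is a multiple of $dw$.

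Let $M_\pm,M$ be the complex Hessians of $u$ at $\zeta_\pm,\zeta$. Let $X_\pm$ be the adapted frames of $M_\pm$, and let $X$ be their average. Since $n=2$, we have $\det X_\pm=T_\pm>0$ and $\det X=\frac12(T_++T_-)$. Replace $\zeta_\pm$ by $\zeta_\pm+X_\pm\tau$ in \eqref{eq:twopoint}, and apply $\sum\partial^2/\partial\tau_i\partial\bar\tau_i$ at $\tau=0$. The matrices $X_\pm$ have the same last row, so the gradient terms coming from the square root cancel. The first term thus contributes
$$
-\frac{U^*(\zeta)}2\sum_\pm\frac{\langle M_\pm,X_\pm\rangle}{U(\zeta_\pm)}=-2\lambda U^*(\zeta)\det X .
$$
By \eqref{eq:Gaveau}, the second one contributes
$$
\theta\langle M,X\rangle\geq2\lambda\theta U(\zeta)\det X\geq2\lambda U^*(\zeta)\det X .
$$
The total is at least $\e|X|^2>0$, which is impossible at a local maximum.
\end{proof}

\subsection{Proof of Theorem \ref{thm:convex}}
We need a convexity estimate that does not degenerate at the boundary. We obtain it by applying Proposition \ref{prop:logconcave} to nearby domains.

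Let $\zeta_0\in\Omega$ with $\nabla u(\zeta_0)\neq0$. Set $e:=\nabla u(\zeta_0)/|\nabla u(\zeta_0)|$, and let $\xi$ be any unit vector with $\xi\cdot\bar e=0$. The map
$$
\Psi(\zeta):=\zeta-c\,\big((\zeta-\zeta_0)\cdot\bar\xi\,\big)^2e
$$
is an automorphism of $\C^2$ with Jacobian $1$. We fix $c>0$, depending only on $\Omega$, so small that $\Psi^{-1}(\Omega)$ is strongly convex for all choices of $\zeta_0$ and $\xi$. The eigenfunction of this domain is $u\circ\Psi$. By Proposition \ref{prop:logconcave}, the function
$$
y\longmapsto\log\big(-u(\zeta_0+y\xi-cy^2e)\big)
$$
is concave near $0\in\R$. Its first derivative vanishes at $0$, so its second derivative gives
$$
Q_{\zeta_0}(\xi)\geq c\,|\nabla u(\zeta_0)| .
$$

Now let $\zeta_0\to q\in\partial\Omega$. The complex line orthogonal to $e$ converges to $T_q^\C$, and the forms $Q_{\zeta_0}$ are bounded by Theorem \ref{thm:known}. Hence
$$
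\liminf_{\zeta\to q}Q_\zeta(\xi)\geq c\,|\nabla u(q)|\,|\xi|^2\qquad\text{for all }\xi\in T_q^\C .
$$
Since $\nabla u(q)\neq0$ and $1-2/n=0$, condition \eqref{eq:crit} holds at every boundary point. Theorem \ref{thm:criterion} gives $u\in C^\infty(\bar\Omega)$. \qed

\begin{rem}
The problem \eqref{eq:EVP} is covariant under biholomorphisms. Theorem \ref{thm:convex} therefore applies to every smooth domain of $\C^2$ that is mapped onto a smooth strongly convex domain by a biholomorphism $\Psi$ extending to a diffeomorphism of the closures, with the density $f=|\det\Psi'|$.
\end{rem}

\end{document}
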